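# Shrinking Ricci solitons with nonnegative isotropic curvature are locally symmetric

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every complete gradient shrinking Ricci soliton of dimension $n\ge5$ with nonnegative isotropic curvature is locally symmetric. No pinching, curvature bound or condition on the potential is assumed. In particular, a shrinker with strictly positive isotropic curvature is a quotient of $S^n$ or $S^{n-1}\times\mathbb R$. This answers a question of Naff.

## 1. Introduction

A *shrinker* is a connected complete Riemannian manifold $(M^n,g)$ with a function $f$ such that $\operatorname{Ric}+\nabla^2f=\frac12g$. The isotropic curvature of an orthonormal four-frame $e=(e_1,\dots,e_4)$ is
$$\operatorname{iso}_e(R)=R_{1313}+R_{1414}+R_{2323}+R_{2424}-2R_{1234}.$$
A metric is *weakly PIC* if $\operatorname{iso}_e\ge0$ for all frames, and *strictly PIC* if $\operatorname{iso}_e>0$ for all frames. It is *uniformly PIC* if $\operatorname{iso}_e\ge\theta\operatorname{scal}>0$ for a constant $\theta>0$. It is *weakly PIC1* or *weakly PIC2* if its product with $\mathbb R$ or $\mathbb R^2$, respectively, is weakly PIC. Weakly PIC2 is equivalent to nonnegative complex sectional curvature.

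### Previous results

In dimension four, weakly PIC shrinkers were classified by Li, Ni and Wang [LNW].

Naff [N] proved that a *uniformly* PIC shrinker of dimension $n\ge12$ is a quotient of $S^n$ or $S^{n-1}\times\mathbb R$. He asked whether strict PIC suffices. His theorem was extended to $n\ge9$ by Z. Chen [C1, C2], and recently to all dimensions by Brendle and Tsiamis [BT, Corollary 1.2]. See also [Cho] for $n=7,8$. These extensions keep the uniformity assumption.

Without uniformity, the classification for $n\ge5$ was known under additional hypotheses.

- Li and Ni [LN] classified shrinkers that are weakly PIC1, or Kähler with nonnegative orthogonal bisectional curvature. For general weakly PIC shrinkers they proved that $\operatorname{Ric}$ is two-nonnegative.
- Z. Chen [C2, Theorem 1.3] classified strictly PIC shrinkers that are weakly PIC1 at some point and have two-nonnegative $\nabla^2f$. These hypotheses force bounded curvature.

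### New results

**Theorem 1.** *Let $(M^n,g,f)$, $n\ge5$, be a weakly PIC shrinker. Then its universal cover is isometric to $N\times\mathbb R^k$, where $0\le k\le n$ and $N$ is a compact symmetric space with $\operatorname{Ric}=\frac12g$, possibly a point.*

Conversely, each such product is a shrinker with nonnegative curvature operator, so every space on the list occurs.

**Corollary 2.** *If a shrinker of dimension $n\ge5$ is weakly PIC, and strictly PIC at one point, then it is a quotient of the round $S^n$ or the round $S^{n-1}\times\mathbb R$.*

### Method

The main case is that of a noncompact, strictly PIC shrinker. On each compact set, its curvature lies in one of the invariant cones of [B2, BT]. The difficulty is to find a single cone that works on all of $M$.

Let $\ell$ measure the failure of the curvature to lie in such a cone. We compare $\ell$ with the barrier $e^{\alpha f}$, where $\alpha<1$ is close to $1$. The comparison closes because the reaction term for $\ell$ is at most $(1+o(1))\operatorname{scal}\cdot\ell$. This estimate is modelled on one of Bamler, Cabezas-Rivas and Wilking [BCW, Proposition 2.2]. The constant $1$ is exactly borderline for our barrier, so we also analyse the equality case. After rescaling, equality would produce a nonflat noncollapsed steady Kähler–Ricci soliton with nonnegative bisectional curvature. Deng and Zhu [DZ] proved that no such soliton exists.

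The main new step is Proposition 6.1, together with Lemma 3.2 and Proposition 5.2. The only input from recent preprints is the family of cones in (F1) below. For $n\ge12$ that family is in the published paper [B2].

## 2. Preliminaries

### Notation and identities

We use the conventions of [N], so $R_{ijij}$ is a sectional curvature. The eigenvalues of $\operatorname{Ric}$ are $\lambda_1\le\dots\le\lambda_n$. A *null frame* is an orthonormal four-frame with $\operatorname{iso}_e=0$. Put
$$I_{ijkl}=\delta_{ik}\delta_{jl}-\delta_{il}\delta_{jk},\qquad (A\wedge\mathrm{id})_{ijkl}=A_{ik}\delta_{jl}-A_{il}\delta_{jk}-A_{jk}\delta_{il}+A_{jl}\delta_{ik},$$
$$Q(R)_{ijkl}=\sum_{p,q}\big(R_{ijpq}R_{klpq}+2R_{ipkq}R_{jplq}-2R_{iplq}R_{jpkq}\big).$$
We use the standard identities $\operatorname{Ric}(Q(R))_{ik}=2\sum_{p,q}R_{ipkq}\operatorname{Ric}_{pq}$ and
$$Q(R+tI)=Q(R)+2t\operatorname{Ric}\wedge\mathrm{id}+2(n-1)t^2I.\tag{2.1}$$

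On a shrinker, $\operatorname{scal}\ge0$ [Ch] and $f$ is proper [CZ]. We normalize $f$ by
$$\operatorname{scal}+|\nabla f|^2=f .$$
With $\Delta_f=\Delta-\nabla_{\nabla f}$ we have (see [N, §2])
$$\Delta_ff=\tfrac n2-f,\qquad \Delta_fR=R-Q(R),\qquad \Delta_f\operatorname{scal}=\operatorname{scal}-2|\operatorname{Ric}|^2 .$$
It follows that
$$\Delta_fe^{\alpha f}=\Big(\frac{\alpha n}2-\alpha(1-\alpha)f-\alpha^2\operatorname{scal}\Big)e^{\alpha f}.\tag{2.2}$$
We also use Naff's barrier $\varphi=(f+n)^2$. It satisfies $\operatorname{scal}/\varphi\to0$ at infinity and
$$\Delta_f\varphi\le n^2-(n-2)f-2f^2\le\varphi.\tag{2.3}$$

By a *soliton* we mean a connected complete gradient Ricci soliton that is shrinking or steady. Every soliton generates a complete ancient Ricci flow [Z]. If a soliton is a Riemannian product, each factor is a soliton: restrict the potential to a slice. If its metric is Kähler, it is a Kähler–Ricci soliton, since the Hessian of the potential is $J$-invariant.

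A weakly PIC Kähler metric has nonnegative orthogonal bisectional curvature. Indeed, the isotropic curvature of $(v,Jv,w,-Jw)$ is $4R(v,Jv,w,Jw)$.

### Cones

A *cone* will mean a closed, convex, $O(n)$-invariant cone $C$ of algebraic curvature tensors. A *supporting functional* at $S\in\partial C$ is a nonzero linear functional $\xi$ with $\xi\ge0$ on $C$ and $\xi(S)=0$. When $I\in\operatorname{int}C$ we always normalize $\xi(I)=1$. If $C$ contains the ball of radius $\rho$ about $I$, then $|\xi|\le1/\rho$.

The cone is *transversally invariant* if $\xi(Q(S))>0$ for every $S\in\partial C\setminus\{0\}$ and every supporting functional $\xi$ at $S$. Equivalently, $Q(S)$ lies in the interior of the tangent cone at $S$.

**Lemma 2.1.** *Let $C$ be a cone with $I\in\operatorname{int}C$. Let $\psi$ be a smooth function on a shrinker such that $R+\psi I\in C$ everywhere. Suppose that $R+\psi I\in\partial C$ at $x_0$, with supporting functional $\xi$. Then, at $x_0$,*
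$$\xi(Q(R))\le\Delta_f\psi-\psi .$$

*Proof.* Extend $\xi$ by parallel transport along geodesics from $x_0$. By $O(n)$-invariance, the function $\xi(R)+\psi$ is nonnegative near $x_0$, and it vanishes at $x_0$. Hence $0\le\xi(R)-\xi(Q(R))+\Delta_f\psi$ at $x_0$, where $\xi(R)=-\psi$. ∎

We will work with the cone
$$\mathcal P=\{R:\ R\text{ is weakly PIC and }\lambda_1+\lambda_2\ge0\}.$$
Its interior consists of the strictly PIC tensors with $\lambda_1+\lambda_2>0$.

### Quoted results

Call a manifold of dimension $m$ *noncollapsed* if there is $\kappa>0$ such that $\operatorname{vol}B(x,r)\ge\kappa r^m$ for every ball on which $\operatorname{scal}\le r^{-2}$. This implies $\kappa$-noncollapsing at all scales in the usual sense, possibly with a different $\kappa$. The property passes to covering spaces, and from $Y\times\mathbb R^k$ to $Y$.

**(F1)** (Brendle–Tsiamis [BT, Theorem 1.3]; Brendle [B2] for $n\ge12$.) For $n\ge5$ there is a continuous family $\hat C(b)$, $b\in(0,B)$, of transversally invariant cones with the following properties.

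- (a) Every compact subset of $\operatorname{int}\mathcal P$ lies in some $\hat C(b)$.
- (b) If $b_j\nearrow B$, there are $\varepsilon_j\to0$ such that $R+\varepsilon_j\operatorname{scal}(R)I$ is weakly PIC1 for all $R\in\hat C(b_j)$.

In [BT], property (a) takes the following form. For each small $\theta>0$ there is $b$ such that, if $R-2\theta\operatorname{scal}I$ is weakly PIC and $\lambda_1+\lambda_2-\theta\operatorname{scal}+t\ge0$ with $t>0$, then $R+2tI\in\hat C(b)$. Letting $t\to0$ gives (a).

**(F2)** (Li–Ni [LN, Theorems 1.2 and 3.1].) The conclusion of Theorem 1 holds for weakly PIC1 shrinkers. It also holds for Kähler shrinkers with nonnegative orthogonal bisectional curvature.

**(F3)** ([LN, Theorem 1.3]; see also [BCW].) A complete ancient Ricci flow that is weakly PIC1 is weakly PIC2. A complete ancient Kähler–Ricci flow with nonnegative orthogonal bisectional curvature has nonnegative bisectional curvature. In dimensions at most three, every complete ancient Ricci flow has nonnegative curvature operator (B.-L. Chen [Ch]).

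**(F4)** (Brendle–Schoen [BS, Proposition 8].) For a weakly PIC Ricci flow of dimension at least four, the set of null frames at any interior time is invariant under parallel transport.

The paper [BS] concerns closed manifolds. The proof of this proposition is local, however: it applies Bony's maximum principle in coordinate charts of the frame bundle. So it applies to weakly PIC solitons.

**(F5)** (Brendle [B1].) A compact weakly PIC Einstein manifold is locally symmetric.

**(F6)** (Li–Wang [LW].) On a shrinker of dimension $n\ge3$ there is $A<\infty$ such that $\|v\|_{2n/(n-2)}^2\le A\int(4|\nabla v|^2+\operatorname{scal}v^2)$ for all compactly supported Lipschitz $v$. Consequently every such shrinker is noncollapsed.

**(F7)** (Deng–Zhu [DZ, Theorem 1.3].) A $\kappa$-noncollapsed complete steady gradient Kähler–Ricci soliton with nonnegative bisectional curvature is flat.

From now on, $n\ge5$.

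## 3. Algebraic estimates

The first lemma is well known.

**Lemma 3.1.** *Let $R$ be weakly PIC. If all isotropic curvatures of $R$ vanish, then $R=0$. Moreover, $|R|\le c_n\operatorname{scal}$ and $\lambda_n\le\frac12\operatorname{scal}$.*

*Proof.* Put $a_p=R_{1p1p}+R_{2p2p}$. For distinct $p,q\ge3$, the sum $a_p+a_q$ is the mean of the isotropic curvatures of $(e_1,e_2,e_p,\pm e_q)$.

If all isotropic curvatures vanish, then $a_3=0$, because there are at least three indices $p\ge3$. So $R_{1313}+R_{2323}=0$ for every orthonormal triple. Permuting the triple shows that all sectional curvatures vanish.

In any dimension at least four, the average of $\operatorname{iso}_e$ over all frames is a positive multiple of $\operatorname{scal}$. Hence $\operatorname{scal}>0$ on nonzero weakly PIC tensors in dimension $n$, and compactness gives $|R|\le c_n\operatorname{scal}$.

Finally, $\operatorname{scal}-2\operatorname{Ric}_{nn}$ is the scalar curvature of the restriction of $R$ to $e_n^\perp$. That restriction is weakly PIC, so this number is nonnegative. ∎

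Call a nonzero weakly PIC tensor *exceptional* if there is an orthonormal basis such that $(e_1,\dots,e_4)$ is a null frame and
$$\sum_{p=5}^n\operatorname{Ric}_{pp}=0 .$$

**Lemma 3.2.** *Let $R\in\partial\mathcal P\setminus\{0\}$, and let $\xi$ be a supporting functional of $\mathcal P$ at $R$ with $\xi(I)=1$. Then*
$$2\xi(\operatorname{Ric}\wedge\mathrm{id})\le\operatorname{scal},$$
*and equality implies that $R$ is exceptional.*

*Proof.* The cone $\mathcal P$ is defined by the nonnegativity of the functionals
$$\tfrac14\operatorname{iso}_e\qquad\text{and}\qquad\tfrac1{2(n-1)}(\operatorname{Ric}_{11}+\operatorname{Ric}_{22}),$$
taken over all orthonormal frames. They form a compact set $\mathcal G$, and each takes the value $1$ on $I$. The convex cone generated by $\mathcal G$ is therefore closed, so it is the dual cone of $\mathcal P$. Thus $\xi$ is a finite convex combination of elements of $\mathcal G$, each of which vanishes at $R$. It suffices to treat $\xi\in\mathcal G$.

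*Case 1: $\xi=\frac1{2(n-1)}(\operatorname{Ric}_{11}+\operatorname{Ric}_{22})$.* The Ricci tensor of $\operatorname{Ric}\wedge\mathrm{id}$ is $(n-2)\operatorname{Ric}+\operatorname{scal}\cdot\mathrm{id}$. Since $\xi(R)=0$,
$$2\xi(\operatorname{Ric}\wedge\mathrm{id})=\frac2{n-1}\operatorname{scal}<\operatorname{scal}.$$

*Case 2: $\xi=\frac14\operatorname{iso}_e$ for a null frame $e$.* Then
$$2\xi(\operatorname{Ric}\wedge\mathrm{id})=\sum_{i=1}^4\operatorname{Ric}_{ii}=\operatorname{scal}-\sum_{p=5}^n\operatorname{Ric}_{pp}.$$
It remains to show that the last sum is nonnegative. For $n\ge6$ this follows from $\lambda_1+\lambda_2\ge0$.

For $n=5$, put $z=e_1+ie_2$, $w=e_3+ie_4$ and $w_t=w+te_5-\frac{t^2}4\bar w$ for $t\in\mathbb C$. The plane spanned by $z$ and $w_t$ is totally isotropic. By the complex form of the weak PIC condition, $R(z,w_t,\bar z,\overline{w_t})\ge0$. At $t=0$ this expression equals $\operatorname{iso}_e(R)=0$. Its mean over the circle $|t|=r$ is therefore
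$$r^2(R_{1515}+R_{2525})+O(r^4).$$
Hence $R_{1515}+R_{2525}\ge0$. Exchanging $z$ and $w$ gives $R_{3535}+R_{4545}\ge0$. Adding these yields $\operatorname{Ric}_{55}\ge0$. ∎

## 4. Two-positivity of the Ricci tensor

The next lemma is a strict version of [LN, Proposition 4.1]. Its algebraic part follows [LN, Lemma 4.1] and [N, Lemma 4.3].

**Lemma 4.1.** *On a strictly PIC shrinker, $\lambda_1+\lambda_2>0$. Thus $R(x)\in\operatorname{int}\mathcal P$ for all $x$.*

*Proof.* Suppose that $\mu=\lambda_1+\lambda_2$ is nonpositive somewhere. Since $\mu/\varphi\to0$ at infinity, the function $\mu/(2(n-1)\varphi)$ attains a minimum $-c\le0$ at some point $x_0$.

Choose an eigenbasis of $\operatorname{Ric}$ at $x_0$ and put $a_k=R_{1k1k}+R_{2k2k}$. Apply Lemma 2.1 to the cone $\{\lambda_1+\lambda_2\ge0\}$, with $\psi=c\varphi$ and $\xi=\frac1{2(n-1)}(\operatorname{Ric}_{11}+\operatorname{Ric}_{22})$. By (2.3),
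$$\sum_{k=1}^na_k\lambda_k\le0.\tag{4.1}$$

Put $b_k=\lambda_k-\mu/2$. Since $a_1=a_2$, $b_1+b_2=0$ and $\sum_ka_k=\mu$, we have
$$\sum_{k=1}^na_k\lambda_k=\frac{\mu^2}2+\sum_{k\ge3}a_kb_k .$$
For $p\ge3$ we have $b_p\ge0$. By Lemma 3.1 and $\mu\le0$,
$$\sum_{k\ge3,\,k\ne p}b_k-b_p=\operatorname{scal}-2\lambda_p-\frac{n-2}2\mu\ge0.\tag{4.2}$$

By strict PIC there is $\varepsilon>0$ such that the numbers $a_k'=a_k-\varepsilon$, $k\ge3$, have nonnegative pairwise sums. We claim that $\sum_{k\ge3}a_k'b_k\ge0$. This is clear if no $a_k'$ is negative. If $a_p'<0$, then $a_k'\ge|a_p'|$ for all other $k\ge3$, and the claim follows from (4.2). Therefore
$$\sum_{k\ge3}a_kb_k\ge\varepsilon\sum_{k\ge3}b_k=\varepsilon\Big(\operatorname{scal}-\frac n2\mu\Big)>0,$$
which contradicts (4.1). ∎

## 5. Null frames and steady limits

We begin with a holonomy argument of the type used in [BS].

**Lemma 5.1.** *Let $X^n$ be a simply connected, nonflat, weakly PIC soliton with a null frame at some point. Then $X$ is weakly PIC2, or Kähler, or Einstein.*

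*Proof.* Suppose first that the holonomy is reducible. By de Rham's theorem, $X=X_1\times X_2$, where both factors are solitons of positive dimension.

A factor of dimension at least four is weakly PIC1, since its product with a geodesic of the other factor is weakly PIC. By (F3), both factors have nonnegative complex sectional curvature, whatever their dimensions. Hence so does $X$.

Suppose now that the holonomy is irreducible. The group $SO(n)$ acts transitively on orthonormal four-frames because $n\ge5$. If it were the holonomy group, (F4) would make every frame null, and $X$ would be flat by Lemma 3.1. In all remaining cases of Berger's classification, including irreducible symmetric spaces, $X$ is Kähler or Einstein. ∎

**Proposition 5.2.** *Let $(X^n,h,u)$ be a noncollapsed, weakly PIC steady soliton. Then its curvature tensor is not exceptional at any point.*

*Proof.* Suppose that $R(x)$ is exceptional with respect to $e_1,\dots,e_n$. In particular $\operatorname{scal}(x)>0$. We pass to the universal cover and apply Lemma 5.1.

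If $X$ is Einstein, the identity $\Delta_u\operatorname{scal}=-2|\operatorname{Ric}|^2$ gives $\operatorname{Ric}=0$, a contradiction. If $X$ is Kähler, it has nonnegative bisectional curvature by (F3). It is then flat by (F7), again a contradiction.

So $X$ is weakly PIC2, and in particular has nonnegative sectional curvature. Then $\operatorname{Ric}\ge0$, and $e_5,\dots,e_n$ lie in the kernel of $\operatorname{Ric}(x)$. Moreover, the symmetric tensor
$$\Delta_u\operatorname{Ric}_{ik}=-2\sum_{p,q}R_{ipkq}\operatorname{Ric}_{pq}$$
is nonpositive. By Hamilton's strong maximum principle [H, §8], $\ker\operatorname{Ric}$ is a parallel subbundle. The corresponding de Rham factor is Ricci-flat with nonnegative sectional curvature, so it is Euclidean. Splitting off only the directions $e_5,\dots,e_n$, we obtain
$$X=Y^4\times\mathbb R^{n-4},\qquad T_xY=\operatorname{span}(e_1,\dots,e_4).$$
Here $Y$ is a simply connected noncollapsed steady soliton. It is weakly PIC2 and has a null frame at $x$.

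We show that $Y$ is Kähler. Orient $Y$ by $e_1,\dots,e_4$. Every self-dual two-vector $\omega\in\Lambda^+_x$ with $|\omega|^2=2$ has the form $v_1\wedge v_2+v_3\wedge v_4$ for a positively oriented orthonormal frame $v$. In this frame $R(\omega,\omega)=R_{1212}+R_{3434}+2R_{1234}$. Hence
$$\operatorname{iso}_v(R)=q(\omega),\qquad\text{where}\quad q(\omega)=\tfrac14\operatorname{scal}|\omega|^2-R(\omega,\omega).$$
So $q$ is a nonnegative quadratic form on the three-dimensional space $\Lambda_x^+$, and its kernel is nontrivial. By the Bianchi identity its trace is $\frac12\operatorname{scal}(x)>0$. The kernel therefore has dimension one or two, and by (F4) it is invariant under holonomy.

Thus the holonomy group preserves a line in $\Lambda_x^+$, namely the kernel or its orthogonal complement. The group is connected, so it fixes this line pointwise. Hence $Y$ carries a nonzero parallel self-dual two-form and is Kähler.

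Since $Y$ has nonnegative sectional curvature, it has nonnegative bisectional curvature. By (F7) it is flat. This contradicts $\operatorname{scal}(x)>0$. ∎

**Lemma 5.3.** *Let $M^n$ be a weakly PIC shrinker. Let $x_j\in M$ satisfy $f(x_j)\to\infty$ and $\operatorname{scal}(x_j)\ge\frac14f(x_j)$. If $R(x_j)/\operatorname{scal}(x_j)\to\bar R$ in some choice of orthonormal frames, then $\bar R$ is not exceptional.*

*Proof.* Put $F_j=f(x_j)$, $g_j=F_jg$ and $u_j=f-F_j$. Then $u_j(x_j)=0$ and
$$\operatorname{Ric}_{g_j}+\nabla^2u_j=\frac{g_j}{2F_j},\qquad\operatorname{scal}_{g_j}+|\nabla u_j|^2_{g_j}=\frac f{F_j}.\tag{5.1}$$
Since $|\nabla f|^2\le f$, we have $f/F_j\to1$ uniformly on $B_g(x_j,1)=B_{g_j}(x_j,\sqrt{F_j})$.

The Ricci flow generated by the shrinker is $g(t)=(1-t)\Phi_t^*g$, where $\Phi_0=\mathrm{id}$ and $\partial_t\Phi_t=(1-t)^{-1}\nabla f\circ\Phi_t$. For $t\le0$ we have $f\circ\Phi_t\le f$, so Lemma 3.1 gives $|R|_{g(t)}\le c_nf$. For large $j$ it follows that
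$$|R|_{g(t)}\le2c_nF_j\qquad\text{on }B_g(x_j,1)\times[-F_j^{-1},0].$$
Shi's local estimates now bound all covariant derivatives of the curvature of $g_j$ on $B_{g_j}(x_j,\frac12\sqrt{F_j})$, uniformly in $j$. By (5.1), all derivatives of $u_j$ are also uniformly bounded there. By (F6) and scale invariance, the metrics $g_j$ are noncollapsed with a common constant.

A subsequence of $(M,g_j,u_j,x_j)$ therefore converges smoothly, in the pointed Cheeger–Gromov sense, to a complete limit $(X,h,u,x)$. The limit is weakly PIC and noncollapsed. By (5.1) it is a steady soliton. We have $\operatorname{scal}_h(x)\ge\frac14$, and $\bar R=R_h(x)/\operatorname{scal}_h(x)$ in a suitable frame. Proposition 5.2 completes the proof. ∎

## 6. A single cone contains the curvature

**Proposition 6.1.** *Let $M^n$ be a strictly PIC shrinker. Then there is $b\in(0,B)$ such that $R(x)\in\hat C(b)$ for all $x\in M$.*

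*Proof.* Let $\Sigma=\{R\in\mathcal P:\operatorname{scal}(R)=1\}$. This set is compact by Lemma 3.1. By Lemma 4.1, $R(x)/\operatorname{scal}(x)\in\Sigma$ for all $x\in M$.

**Step 1: choice of the barrier.** Let $\mathcal K\subset\Sigma$ be the set of all limits $\bar R$ as in Lemma 5.3. It may be empty. It is closed by a diagonal argument, hence compact.

Consider the pairs $(\bar R,\xi)$, where $\bar R\in\Sigma\cap\partial\mathcal P$ and $\xi$ is a normalized supporting functional of $\mathcal P$ at $\bar R$. They form a compact set. On it define the continuous function
$$\Lambda(\bar R,\xi)=2\xi\big(\operatorname{Ric}(\bar R)\wedge\mathrm{id}\big).$$
By Lemma 3.2, $\Lambda\le1$. By Lemmas 3.2 and 5.3, $\Lambda<1$ whenever $\bar R\in\mathcal K$. So we can fix $\alpha\in(\frac12,1)$ such that
$$\Lambda(\bar R,\xi)<\alpha\qquad\text{whenever }\bar R\in\mathcal K.\tag{6.1}$$

**Step 2: choice of the cones.** Fix a closed ball $D\subset\operatorname{int}\mathcal P$ of positive radius centred at $I$. For each integer $j\ge1$, the set $D\cup(\Sigma+j^{-1}I)$ is a compact subset of $\operatorname{int}\mathcal P$. By (F1)(a) it lies in a cone $C_j=\hat C(b_j)$. Then $I\in\operatorname{int}C_j$, and
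$$T+tI\in C_j\qquad\text{for all }T\in\mathcal P\text{ and }t\ge\operatorname{scal}(T)/j.\tag{6.2}$$
Define a continuous function on $M$ by
$$\ell_j(x)=\min\{t\ge0:R(x)+tI\in C_j\}.$$
By (6.2),
$$0\le\ell_j\le\operatorname{scal}/j\le f/j.\tag{6.3}$$

If $\Omega\subset M$ is compact, Lemma 4.1 gives $\varepsilon>0$ such that $T=R-\varepsilon\operatorname{scal}I\in\mathcal P$ on $\Omega$. Since $\operatorname{scal}(T)\le\operatorname{scal}(R)$, (6.2) shows that
$$\ell_j=0\text{ on }\Omega\qquad\text{for all }j\ge1/\varepsilon.\tag{6.4}$$

We must show that $\ell_j\equiv0$ for some $j$. Suppose that this fails for every $j$. Then $M$ is noncompact by (6.4).

**Step 3: the maximum principle.** By (6.3), the function $\ell_je^{-\alpha f}$ tends to zero at infinity. It therefore attains a positive maximum $m_j$ at some point $x_j$. By (6.4), $f(x_j)\to\infty$.

We have $R+m_je^{\alpha f}I\in C_j$ on $M$. At $x_j$ this tensor equals $S_j=R+\ell_jI\in\partial C_j$. Let $\xi_j$ be a normalized supporting functional of $C_j$ at $S_j$. Lemma 2.1 and (2.2) give, at $x_j$,
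$$\xi_j(Q(R))\le\ell_j\Big(\frac{\alpha n}2-1-\alpha(1-\alpha)f-\alpha^2\operatorname{scal}\Big).$$
The invariance of $C_j$ and (2.1) give
$$0\le\xi_j(Q(S_j))=\xi_j(Q(R))+2\ell_j\,\xi_j(\operatorname{Ric}\wedge\mathrm{id})+2(n-1)\ell_j^2 .$$
Combining these and dividing by $\ell_j(x_j)>0$, we obtain, at $x_j$,
$$\alpha(1-\alpha)f+\alpha^2\operatorname{scal}\le2\xi_j(\operatorname{Ric}\wedge\mathrm{id})+2(n-1)\ell_j+\frac n2.\tag{6.5}$$

**Step 4: passage to the limit.** Identify each $T_{x_j}M$ with $\mathbb R^n$ by an orthonormal frame. The $\xi_j$ are uniformly bounded because $D\subset C_j$. After passing to a subsequence,
$$\xi_j\to\xi,\qquad\frac{R(x_j)}{\operatorname{scal}(x_j)}\to\bar R\in\Sigma,\qquad\frac{\operatorname{scal}(x_j)}{f(x_j)}\to\sigma\in[0,1].$$
We have $\xi(I)=1$, and (6.2) gives $\xi\ge0$ on $\mathcal P$. Since $\xi_j(R(x_j))=-\ell_j(x_j)$, (6.3) gives $\xi(\bar R)=0$. So $\bar R\in\partial\mathcal P$, and $\xi$ is a supporting functional of $\mathcal P$ at $\bar R$.

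Write $\Lambda=\Lambda(\bar R,\xi)$. Divide (6.5) by $f(x_j)$, use (6.3), and let $j\to\infty$. This yields
$$\alpha(1-\alpha)+\alpha^2\sigma\le\Lambda\sigma.\tag{6.6}$$
Since $\Lambda\le1$, it follows that
$$\sigma\ge\frac\alpha{1+\alpha}>\frac13 .$$
Hence $\operatorname{scal}(x_j)\ge\frac14f(x_j)$ for large $j$, and so $\bar R\in\mathcal K$. By (6.1), $\Lambda<\alpha$.

On the other hand, $\sigma\le1$, so the left side of (6.6) is at least $\alpha(1-\alpha)\sigma+\alpha^2\sigma=\alpha\sigma$. As $\sigma>0$, this gives $\Lambda\ge\alpha$, a contradiction. ∎

## 7. Proof of the main results

Once the curvature lies in one cone of the family, Naff's continuity argument [N, Theorem 1.3] applies. We include it in a form that uses only (F1).

**Proposition 7.1.** *A strictly PIC shrinker $M^n$ is weakly PIC1.*

*Proof.* Let $J$ be the set of $b\in(0,B)$ such that $R\in\hat C(b)$ on all of $M$. It is nonempty by Proposition 6.1, and closed by the continuity of the family. We show that it is open. Let $b\in J$ and $C=\hat C(b)$.

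The cone $C$ is nonzero and transversally invariant, so it has nonempty interior. It contains tensors of positive scalar curvature, hence also an interior point of positive scalar curvature. Averaging that point over $O(n)$ shows that $I\in\operatorname{int}C$. So the normalized supporting functionals of $C$ are bounded. By compactness there is $\eta>0$ such that
$$\xi(Q(S))\ge\eta|S|^2\tag{7.1}$$
for all $S\in\partial C$ and all normalized supporting functionals $\xi$ at $S$.

Given $\delta\in(0,1)$, let $c\ge0$ be minimal such that
$$S=R+(c\varphi-\delta\operatorname{scal})I\in C\qquad\text{on }M .$$
Suppose that $c>0$. Since $\operatorname{scal}/\varphi\to0$ at infinity, $S\in\partial C$ at some point $x_0$. Let $\xi$ be a supporting functional there. Lemma 2.1 and (2.3) give
$$\xi(Q(R))\le2\delta|\operatorname{Ric}|^2\qquad\text{at }x_0 .$$
Because $R\in C$ and $I\in\operatorname{int}C$, we have $-\delta\operatorname{scal}\le c\varphi-\delta\operatorname{scal}\le0$ at $x_0$. Thus $|S-R|\le\delta|I|\operatorname{scal}$ there, and (7.1) gives
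$$\xi(Q(R))\ge(\eta-L\delta)|R|^2,$$
where $L$ depends only on $n$ and $C$. Since $R(x_0)\ne0$, the two bounds are incompatible when $\delta$ is small in terms of $n$ and $C$.

For such $\delta$ we therefore have $c=0$, that is, $R/\operatorname{scal}\in C+\delta I$ on $M$. The tensors $R/\operatorname{scal}$ are bounded by Lemma 3.1, so they lie in a compact subset of $\operatorname{int}C$. By continuity and convexity, this subset lies in $\hat C(b')$ for all $b'$ near $b$. So $J$ is open.

Hence $J=(0,B)$, and (F1)(b) shows that $M$ is weakly PIC1. ∎

**Proof of Theorem 1.** The universal cover of $M$ is again a weakly PIC shrinker, so we may assume that $M$ is simply connected. If $M$ is flat, it is $\mathbb R^n$. Assume that it is not flat.

If $M$ has no null frame, it is strictly PIC. It is then weakly PIC1 by Proposition 7.1, and (F2) gives the conclusion.

If $M$ has a null frame, Lemma 5.1 shows that it is weakly PIC2, Kähler or Einstein. In the first two cases (F2) applies. In the Einstein case, $\operatorname{scal}>0$ by Lemma 3.1, so $M$ is compact by Myers' theorem. It is then symmetric by (F5).

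In every case $M=N\times\mathbb R^k$ with $N$ compact and symmetric. The factor $N$ is a compact shrinker of constant scalar curvature. Its potential has constant Laplacian and so is constant, which gives $\operatorname{Ric}_N=\frac12g_N$. ∎

**Proof of Corollary 2.** By Theorem 1, the universal cover is homogeneous and has nonnegative curvature operator. It is therefore strictly PIC everywhere and weakly PIC2. By [N, Theorem 1.1], a shrinker of dimension $n\ge5$ with these two properties is a quotient of the round $S^n$ or the round $S^{n-1}\times\mathbb R$. ∎

## References

[BCW] R. Bamler, E. Cabezas-Rivas, B. Wilking, *The Ricci flow under almost non-negative curvature conditions*, Invent. Math. 217 (2019).

[B1] S. Brendle, *Einstein manifolds with nonnegative isotropic curvature are locally symmetric*, Duke Math. J. 151 (2010).

[B2] S. Brendle, *Ricci flow with surgery on manifolds with positive isotropic curvature*, Ann. of Math. 190 (2019).

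[BS] S. Brendle, R. Schoen, *Classification of manifolds with weakly 1/4-pinched curvatures*, Acta Math. 200 (2008); arXiv:0705.3963.

[BT] S. Brendle, R. Tsiamis, *Ricci flow on manifolds with positive isotropic curvature in all dimensions*, arXiv:2610.02325.

[CZ] H.-D. Cao, D. Zhou, *On complete gradient shrinking Ricci solitons*, J. Differential Geom. 85 (2010).

[Ch] B.-L. Chen, *Strong uniqueness of the Ricci flow*, J. Differential Geom. 82 (2009).

[C1] Z. Chen, *Manifolds with positive isotropic curvature of dimension at least nine*, arXiv:2410.21078.

[C2] Z. Chen, *On shrinking Ricci solitons with positive isotropic curvature in higher dimensions*, arXiv:2509.13183.

[Cho] Cho, *Pinching cones for positive isotropic curvature in dimensions seven and eight*, arXiv:2608.26598.

[DZ] Y. Deng, X. Zhu, *Rigidity of κ-noncollapsed steady Kähler–Ricci solitons*, Math. Ann. 377 (2020); arXiv:1604.00142, under the title *Asymptotic behavior of positively curved steady Ricci solitons, II*.

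[H] R. Hamilton, *Four-manifolds with positive curvature operator*, J. Differential Geom. 24 (1986).

[LN] X. Li, L. Ni, *Kähler–Ricci shrinkers and ancient solutions with nonnegative orthogonal bisectional curvature*, J. Math. Pures Appl. 138 (2020); arXiv:1903.02615.

[LNW] X. Li, L. Ni, K. Wang, *Four-dimensional gradient shrinking solitons with positive isotropic curvature*, Int. Math. Res. Not. (2018); arXiv:1603.05264.

[LW] Y. Li, B. Wang, *Heat kernel on Ricci shrinkers*, Calc. Var. Partial Differential Equations 59 (2020); arXiv:1901.05691.

[N] K. Naff, *Shrinking Ricci solitons with positive isotropic curvature*, arXiv:1905.10305.

[Z] Z.-H. Zhang, *On the completeness of gradient Ricci solitons*, Proc. Amer. Math. Soc. 137 (2009).

Where an arXiv version is listed, theorem numbers refer to that version.
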